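\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{On the Symmetry and Mass Concentration of Attractive Condensates in a Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ground states of focusing Schr\"odinger functionals with a magnetic field in two and three dimensions. For a constant field of any strength, and more generally for a radially non-decreasing field, we prove that every ground state is positive and axially symmetric, up to a phase and a magnetic translation. In particular, an attractive planar condensate in a rotating isotropic harmonic trap has no vortices at any coupling and speed for which a ground state exists. The proof rests on a rearrangement inequality for the magnetic kinetic energy. For non-monotone fields symmetry can fail: near the critical coupling the mass concentrates at the flattest minimum of the field.
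\end{abstract}

\section{Introduction and Main Results}

The response of a trapped Bose gas to rotation depends on the sign of the interaction. A repulsive condensate forms quantized vortices, and the minimizers of its Gross-Pitaevskii (GP) functional lose the symmetry of the trap \cite{S}. An attractive condensate in a harmonic trap is expected to remain free of vortices \cite{WGS} until it collapses. Since the Coriolis force acts like a constant magnetic field, this is an instance of a general question: is the ground state of a focusing nonlinear Schr\"odinger equation in a constant magnetic field symmetric about a field line? We show that it is, with no restriction on the field or on the coupling.

Let $d=2$ or $3$. Points of $\R^d$ are written as $X=x\in\R^2$ or $X=(x,z)\in\R^2\times\R$, and $r=|x|$. The field is perpendicular to the $x$-plane. For the first two theorems we assume about its strength that
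\begin{equation}\label{as:B}
B=B(r)\ \text{ is continuous, non-decreasing, and positive for } r>0\,.
\end{equation}
This includes all constant fields. With $x^\perp=(-x_2,x_1)$ we put
\begin{equation}\label{gauge}
\alpha(r)=\frac1r\int_0^rB(s)s\,ds\,,\qquad h(r)=\int_0^r\alpha(s)\,ds\,,\qquad A(x)=\alpha(r)\frac{x^\perp}{r}\,,
\end{equation}
so that $\curl A=\Delta h=B$. We write $\nabla_A=\nabla_x-iA$ and $H^1_A=\{\psi\in L^2(\R^2):\nabla_A\psi\in L^2\}$.

The trap is a locally bounded function $W=W(r,z)\geq0$ which is non-decreasing in $r$; it may vanish identically. The one-body energy is
\begin{equation}\label{def:K}
K(\psi)=\int_{\R^d}\big(|\nabla_A\psi|^2+|\partial_z\psi|^2+W|\psi|^2\big)\,dX\,,
\end{equation}
and $\h$ is the space of complex-valued $\psi\in L^2(\R^d)$ for which it is finite. For $d=2$ everything involving $z$ is to be omitted. The attraction is one of
\begin{equation}\label{def:I}
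I(\psi)=\int_{\R^d}|\psi|^p\,dX\qquad\text{or}\qquad I(\psi)=\iint_{\R^3\times\R^3}\frac{|\psi(X)|^2|\psi(X')|^2}{|X-X'|}\,dX\,dX'\,.
\end{equation}
In the first case $2<p<\infty$ for $d=2$ and $2<p<6$ for $d=3$. In the second case, which is Pekar's polaron model, we set $p=4$. By a \emph{ground state} we mean a minimizer of either of the problems
\begin{equation}\label{P}
\inf_{\psi\in\h,\ \|\psi\|_2=1}\big\{K(\psi)-gI(\psi)\big\}\,,\qquad\qquad \inf_{0\neq\psi\in\h}\frac{K(\psi)+\lambda\|\psi\|_2^2}{I(\psi)^{2/p}}\,,
\end{equation}
where $g>0$, and where $\lambda\in\R$ is such that the second infimum is positive. If $B$ is constant and $W$ does not depend on $x$, both problems are invariant under the magnetic translations
\[
(T_y\psi)(x,z)=e^{iA(y)\cdot x}\,\psi(x-y,z)\,,\qquad y\in\R^2\,.
\]

The existence of ground states in a constant field goes back to Esteban and Lions \cite{EL}; for the polaron see \cite{GHW}. Their symmetry has been established in perturbative regimes. Bonheure, Nys and Van Schaftingen \cite{BNV} proved symmetry and uniqueness for weak fields. Guo, Luo and Yang \cite{GLY} proved that minimizers in a rotating harmonic trap are real and vortex-free if the speed is fixed below the trap frequency and the coupling is close enough to its critical value. Dolbeault, Esteban, Laptev and Loss \cite{DELL} bounded the second infimum in (\ref{P}) from both sides, and gave numerical evidence for radial optimizers in the plane. To our knowledge the general case has remained open.

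The difficulty is that $\psi$ is complex-valued, so that moving planes are not available, and that the symmetric decreasing rearrangement $|\psi|^*$ can have a larger magnetic energy than $\psi$. This happens, for example, for $\psi=(x_1+ix_2)e^{-Br^2/4}$ in a constant field. We therefore begin by constructing a rearrangement adapted to the field.

Let $\tau(r)=\int_{|x|<r}e^{-2h}\,dx$. By (\ref{as:B}), $T=\tau(\infty)$ is finite. For $\psi\in L^2(\R^2)$ define a continuous function $M$ on $[0,T]$ by
\[
M(\tau(r))=\int_{|x|<r}\big(|\psi|^*\big)^2\,dx\,.
\]
Let $\overline M$ be its least concave majorant, with right derivative $\overline M'$, and set
\begin{equation}\label{def:sharp}
\psi^\#(x)=e^{-h(r)}\sqrt{\overline M'(\tau(r))}\,.
\end{equation}
Thus $e^h\psi^\#$ is non-negative, radial and non-increasing. As usual, $E^*$ denotes the centered disc with the same area as $E$.

\begin{thm}\label{thm1}
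Suppose $B$ satisfies (\ref{as:B}), and let $\psi,\psi_1,\psi_2\in L^2(\R^2)$.
\begin{enumerate}
\item $\|\psi^\#\|_2=\|\psi\|_2$, and $\int_E|\psi|^2\leq\int_{E^*}(\psi^\#)^2$ for every set $E$ of finite area.
\item $\|\psi_1^\#-\psi_2^\#\|_2\leq\big\||\psi_1|-|\psi_2|\big\|_2$.
\item If $\psi\in H^1_A$, then $\psi^\#\in H^1_A$ and
\begin{equation}\label{PS}
\int_{\R^2}|\nabla_A\psi^\#|^2\,dx\leq\int_{\R^2}|\nabla_A\psi|^2\,dx\,.
\end{equation}
\end{enumerate}
\end{thm}

For constant $B$, Theorem~\ref{thm1} contains two known results. By part 1, $\psi^\#$ vanishes outside $E^*$ if $\psi$ vanishes outside $E$, which gives the magnetic Faber-Krahn inequality of Erd\H{o}s \cite{E}. If $\psi$ lies in the lowest Landau level, (\ref{PS}) forces $\psi^\#$ to be a Gaussian, and part 1 becomes the concentration inequality of Nicola and Tilli \cite{NT}.

\bigskip

\emph{The principal result} of this paper is the following.

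\begin{thm}\label{thm2}
Let $d\in\{2,3\}$, and let $B$, $W$ and $I$ be as above. The infima in (\ref{P}) do not change if $\psi$ is restricted to be real-valued. Every ground state has the form
\begin{equation}\label{form}
\psi=e^{i\theta}\,T_y\varphi\,,\qquad\theta\in\R\,,\quad y\in\R^2\,,
\end{equation}
where $\varphi=\varphi(r,z)$ is a strictly positive ground state and $e^h\varphi$ is strictly decreasing in $r$. Moreover, $y=0$ unless $B$ is constant and $W$ is independent of $x$.
\end{thm}

On real functions the field acts as the scalar potential $\alpha(r)^2$, which equals $B^2r^2/4$ for constant $B$. The sharp constants in the magnetic interpolation inequalities defined by (\ref{P}) are therefore those of a harmonic oscillator. In the plane we also obtain uniqueness. Indeed, for constant $B$, $\lambda>-B$ and $p>2$, the equation $-\Delta\varphi+(B^2r^2/4+\lambda)\varphi=\varphi^{p-1}$ in $\R^2$ has exactly one positive radial solution of finite energy \cite{HO,SW}. Hence for $W=0$ the second problem in (\ref{P}) has only one minimizer, up to constant factors and magnetic translations.

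To return to condensates, let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\R^2)$, which is unique \cite{K}, and let $a^*=\|Q\|_2^2$. We recall that $\|\nabla Q\|_2^2=\frac12\|Q\|_4^4=a^*$ and that \cite{W}
\begin{equation}\label{GN}
\frac{a^*}2\int_{\R^2}|u|^4\leq\int_{\R^2}|\nabla u|^2\int_{\R^2}|u|^2\,,\qquad u\in H^1(\R^2)\,.
\end{equation}
The GP energy in a trap $V$ rotating with speed $\Omega$ is
\begin{equation}\label{rot}
\int_{\R^2}\Big(|(\nabla-i\Omega x^\perp)\psi|^2+\big(V-\Omega^2r^2\big)|\psi|^2-\frac a2|\psi|^4\Big)dx\,,\qquad\|\psi\|_2=1\,.
\end{equation}

\begin{cor}\label{cor}
Let $0<a<a^*$ and $\Omega>0$. Suppose $V$ is radial and locally bounded, and $V-\Omega^2r^2$ is non-decreasing. Then the infimum of (\ref{rot}) is attained and equals its value at $\Omega=0$. Every minimizer is a positive radial minimizer of the problem with $\Omega=0$, up to a constant phase and, if $V-\Omega^2r^2$ is constant, a magnetic translation.
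\end{cor}

For $V=r^2$ this covers all $0<\Omega\leq1$ and $0<a<a^*$, which is the entire range in which attractive rotating ground states exist.

\bigskip

Our last result describes the collapse in a general field, and shows that monotonicity cannot be dropped from (\ref{as:B}). Let $A$ now be any continuous vector field on $\R^2$ whose distributional curl $B$ is continuous and non-negative, with $B(x)\to\infty$ as $|x|\to\infty$. There is no scalar trap:
\begin{equation}\label{def:e}
E_a(\psi)=\int_{\R^2}\Big(|\nabla_A\psi|^2-\frac a2|\psi|^4\Big)dx\,,\qquad e(a)=\inf_{\psi\in H^1_A,\ \|\psi\|_2=1}E_a(\psi)\,.
\end{equation}
We consider two cases.
\begin{itemize}
\item[(a)] $\min B>0$. Then we put $\nu=0$, $\kappa=\min B$ and $\mathcal Z=\{B=\kappa\}$.
\item[(b)] $B$ has finitely many zeros $x_1,\dots,x_n$, and $B(x)/|x-x_i|^{\nu_i}$ has a finite positive limit at $x_i$ for some $\nu_i>0$. Then we put $\nu=\max_i\nu_i$,
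\[
\kappa_i=\lim_{x\to x_i}\frac{B(x)}{|x-x_i|^\nu}\in(0,\infty]\,,\qquad\kappa=\min_i\kappa_i\,,\qquad\mathcal Z=\{x_i:\kappa_i=\kappa\}\,.
\]
\end{itemize}
In both cases the relevant length is
\begin{equation}\label{def:l}
\ell_a=\left(\frac{(\nu+2)^2\,(a^*-a)}{(\nu+1)\,\kappa^2\int_{\R^2}|x|^{2\nu+2}Q^2\,dx}\right)^{\frac1{2\nu+4}}.
\end{equation}

\begin{thm}\label{thm3}
In cases (a) and (b), the problem (\ref{def:e}) has a minimizer $\psi_a$ for each $0<a<a^*$, and
\begin{equation}\label{en}
\lim_{a\nearrow a^*}\frac{a^*\ell_a^2}{a^*-a}\,e(a)=\frac{\nu+2}{\nu+1}\,.
\end{equation}
Every sequence $a_k\nearrow a^*$ has a subsequence along which, for some $x_0\in\mathcal Z$ and some points $y_k\to x_0$,
\begin{equation}\label{conv}
\ell_{a_k}\big|\psi_{a_k}(y_k+\ell_{a_k}\,\cdot\,)\big|\to\frac{Q}{\|Q\|_2}\qquad\text{in }H^1(\R^2)\,.
\end{equation}
In case (b) one can take $y_k=x_0$.
\end{thm}

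In particular, if such a field is radial and $B(0)>\min B>0$, then $|\psi_a|$ is not radial for $a$ close to $a^*$. Collapse in a constant field was analyzed in \cite{LNR,DNR}, and semiclassical concentration in strong variable fields in \cite{DV}.

Our strategy for Theorem~\ref{thm3} comes from the work of Guo and Seiringer \cite{GS} on scalar traps. They split the energy of a non-negative function into the deficit in (\ref{GN}) and a remainder, bound the pieces from below by quantities that one radial profile attains simultaneously, and read off the shape and position of the minimizer from the cases of equality. In a magnetic field the passage from $\psi$ to $|\psi|$ discards the field, and this has to be repaired. Lemma~\ref{lem:id} below trades a fraction of $|\nabla|\psi||^2$, which may depend on the value of $|\psi|$, for a term in which $B$ acts as a trap. Near $a^*$ this allows us to carry out the blow-up analysis of \cite{GS}, and gives Theorem~\ref{thm3}. If the fraction is optimized on each level set, the lower bound is exact at every coupling, and the cases of equality give Theorem~\ref{thm2}.

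Several tools are borrowed. The trade with a constant fraction is due to Loss and Thaller \cite{LT}, and was used in \cite{DELL}. For constant $B$, the inequality in Lemma~\ref{lem:E} is a form of the level set estimate of Erd\H{o}s \cite{E}. The concave majorant in (\ref{def:sharp}) is Halperin's level function construction \cite{H}, and part 2 of Theorem~\ref{thm1} uses an argument of Crandall and Tartar \cite{CT}. For linear problems with monotone potentials, the vanishing of the ground state angular momentum was proved by Avron, Herbst and Simon \cite{AHS}.

Sections 2, 3 and 4 contain the proofs of the three theorems. The standard facts on rearrangements and on $H^1_A$ that we use can be found in \cite{LL}.

\section{Proof of Theorem~\ref{thm1}}

All integrals in this section are over $\R^2$ unless stated otherwise, and $\nabla^\perp=(-\partial_2,\partial_1)$. The first lemma requires no symmetry of the field.

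\begin{lem}\label{lem:id}
Let $A$ be continuous, and let $B=\curl A$ be continuous and non-negative. For $\psi\in H^1_A$ put $f=|\psi|$ and $w=\im(\bar\psi\nabla_A\psi)/f$, with $w=0$ where $f=0$. Let $c$ be a bounded Borel function on $[0,\infty)$, and let $\Gamma(t)=2\int_0^tc(s)s\,ds$. Then
\begin{equation}\label{id}
\int|\nabla_A\psi|^2=\int\big(1-c(f)^2\big)|\nabla f|^2+\int B\,\Gamma(f)+\int\big|w-c(f)\nabla^\perp f\big|^2\,.
\end{equation}
\end{lem}

\noindent{\bf Proof.} We have $\nabla_A\psi=(\psi/f)(\nabla f+iw)$ a.e.\ on $\{f>0\}$, while $\nabla_A\psi$ and $\nabla f$ vanish a.e.\ on $\{f=0\}$. Hence, with $D_1,D_2$ the components of $\nabla_A$,
\[
|\nabla_A\psi|^2=|\nabla f|^2+|w|^2\,,\qquad w\cdot\nabla^\perp f=\im\big(\overline{D_1\psi}\,D_2\psi\big)\,.
\]
Expanding the last square in (\ref{id}), we see that it suffices to prove
\begin{equation}\label{flux}
2\int c(f)\,\im\big(\overline{D_1\psi}\,D_2\psi\big)=\int B\,\Gamma(f)\,.
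\end{equation}

Suppose first that $\psi\in C_0^\infty(\R^2)$ and $c\in C_0^\infty((0,\infty))$. On the open set $\{f>0\}$ the field $v=\im(\nabla\psi/\psi)$ is smooth and curl-free, and $w=f(v-A)$. The function $\Gamma(f)$ is smooth, with compact support in this set. The left side of (\ref{flux}) thus equals
\[
\int(v-A)\cdot\nabla^\perp\Gamma(f)=-\int\Gamma(f)\curl(v-A)=\int B\,\Gamma(f)\,.
\]
For fixed $\psi$, both sides of (\ref{flux}) are integrals of $c$ against finite signed measures on $(0,\infty)$. These measures therefore coincide, and (\ref{flux}) holds for all bounded Borel $c$. The choice $c=1$ gives $\int B|\psi|^2\leq\int|\nabla_A\psi|^2$.

For general $\psi\in H^1_A$, take $\psi_n\in C_0^\infty$ converging to $\psi$ in $H^1_A$ and a.e. By the last inequality, $\psi_n\to\psi$ also in $L^2(B\,dx)$. Since $|\Gamma(s)-\Gamma(t)|\leq\|c\|_\infty|s^2-t^2|$, we can pass to the limit in (\ref{flux}) for bounded continuous $c$. The extension to Borel $c$ follows as before.
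\qed
\bigskip

For the rest of this section we assume (\ref{as:B}) and (\ref{gauge}). We need two elementary facts. First, let $u(r)$ be non-increasing and locally absolutely continuous on $(0,\infty)$, with $u(\infty)=0$. Since $(r\alpha)'=rB$, Fubini's theorem gives
\begin{equation}\label{parts}
\int Bu=\int\alpha|u'|\,.
\end{equation}
Applying this to $u^2$, we find for such $u$ that
\begin{equation}\label{radial}
\int|\nabla_Au|^2=\int\big(u'^2+\alpha^2u^2\big)=\int\big(|u'|-\alpha u\big)^2+\int Bu^2\,.
\end{equation}

Second, let $P\geq0$ be radial and non-decreasing, and let $u\geq0$ be radial and strictly decreasing. Then
\begin{equation}\label{shift}
\int P\,u(\cdot-y)=\int P\,u<\infty\quad\Longrightarrow\quad y=0\ \text{ or $P$ is constant a.e.}
\end{equation}
Indeed, twice the difference of the two integrals equals
\[
\int\big(P(x)-P(x-y)\big)\big(u(x-y)-u(x)\big)\,dx\,,
\]
and the integrand is non-negative. If $y\neq0$ and it vanishes a.e., then $P$ has period $y$, and a radially monotone periodic function is constant.

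We shall also use the theorem of Brothers and Ziemer \cite{BZ} (see also \cite{BF}): if $0\leq u\in H^1(\R^2)$, $\|\nabla u\|_2=\|\nabla u^*\|_2$, and $\nabla u^*\neq0$ a.e.\ on $\{0<u^*<\sup u^*\}$, then $u$ is a translate of $u^*$.

\begin{lem}\label{lem:E}
Let $\psi\in H^1_A$ and $q=|\psi|^*$. Then
\begin{equation}\label{E}
\int|\nabla_A\psi|^2\geq\int\big[\,|q'|-\alpha q\,\big]_+^2+\int Bq^2\,.
\end{equation}
Suppose in addition that $q\in C^1(\R^2)$, that $|q'|>\alpha q>0$ for all $r>0$, and that equality holds in (\ref{E}). Then $\psi=e^{i\theta}T_yq$ for some $\theta$ and $y$, where $y=0$ unless $B$ is constant.
\end{lem}

\noindent{\bf Proof.} Since $f=|\psi|\in H^1$, also $q\in H^1$, so $q$ is locally absolutely continuous in $r>0$. Let $\rho(t)=\inf\{r:q(r)\leq t\}$. If $q'(r)$ exists and is negative, then $\rho(q(r))=r$. We can therefore define a Borel function $c$ with values in $[0,1]$ by
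\[
c(t)=\min\Big\{1,\frac{\alpha(\rho(t))\,t}{|q'(\rho(t))|}\Big\}
\]
if $q'(\rho(t))$ exists and is negative, and $c(t)=1$ otherwise. It satisfies $c(q)=\min\{1,\alpha q/|q'|\}$ a.e.\ on $\{q'\neq0\}$.

We insert this $c$ in (\ref{id}). The function $\Phi(t)=\int_0^t\sqrt{1-c^2}$ is Lipschitz and non-decreasing, so $\Phi(f)^*=\Phi(q)$. The P\'olya-Szeg\H{o} inequality yields
\begin{equation}\label{E1}
\int\big(1-c(f)^2\big)|\nabla f|^2=\int|\nabla\Phi(f)|^2\geq\int|\nabla\Phi(q)|^2=\int\big(1-c(q)^2\big)q'^2\,.
\end{equation}
Since $B$ is non-decreasing, $\int_{\{f>s\}}B\geq\int_{\{q>s\}}B$ for all $s>0$. Integrating against $2c(s)s\,ds$ and using (\ref{parts}), we obtain
\begin{equation}\label{E2}
\int B\,\Gamma(f)\geq\int B\,\Gamma(q)=2\int c(q)\,\alpha q|q'|\,.
\end{equation}
By the choice of $c$,
\[
\big(1-c(q)^2\big)q'^2+2c(q)\,\alpha q|q'|=\big[\,|q'|-\alpha q\,\big]_+^2+2\alpha q|q'|\qquad\text{a.e.}
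\]
The last term integrates to $\int Bq^2$ by (\ref{parts}). This proves (\ref{E}).

Under the additional assumptions $0<c<1$ on $(0,q(0))$. Thus $\Phi$ and $\Gamma$ are strictly increasing on $[0,q(0)]$, and $\nabla\Phi(q)\neq0$ away from the origin. Equality in (\ref{E1}) and the Brothers-Ziemer theorem give $f=q(\cdot-y)$ for some $y$. By equality in (\ref{E2}) and (\ref{shift}), $y=0$ unless $B$ is constant. In either case $A(x)-A(x-y)=A(y)$.

Finally, the last term in (\ref{id}) vanishes, so that $w=c(f)\nabla^\perp f=-fA(\cdot-y)$. The function $\omega=\psi/f\in H^1_{\rm loc}$ has modulus one and satisfies
\[
\im(\bar\omega\nabla\omega)=A+w/f=A(y)\,.
\]
Hence $\omega\,e^{-iA(y)\cdot x}$ is constant.
\qed
\bigskip

By (\ref{radial}), the right side of (\ref{E}) equals the magnetic energy of $q$ only if $e^hq$ is non-increasing. The passage from $q$ to $\psi^\#$ removes this defect, as we now show. We write $q=|\psi|^*$ and $\varphi=\psi^\#$.

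The function $\overline M$ is continuous and non-decreasing on $[0,T]$, agrees with $M$ at both endpoints, and is affine on each component of $\{\overline M>M\}$. Consequently
\begin{equation}\label{maj}
\int_{|x|<r}\varphi^2=\overline M(\tau(r))\geq\int_{|x|<r}q^2\,,\qquad\text{with equality for }r=\infty\,.
\end{equation}
Since $\int_E|\psi|^2\leq\int_{E^*}q^2$, this proves part 1 of Theorem~\ref{thm1}. By the layer cake representation, (\ref{maj}) implies for radial $P\geq0$ that
\begin{equation}\label{maj2}
\int P\varphi^2\geq\int Pq^2\ \text{ if $P$ is non-increasing},\qquad\int P\varphi^2\leq\int Pq^2\ \text{ if $P$ is non-decreasing}.
\end{equation}

To prove part 2, we first note that $|\psi_1|\leq|\psi_2|$ implies $\psi_1^\#\leq\psi_2^\#$. Indeed, for $s>0$ the set $\{\overline M'>s\}$ is the interval $[0,\tau_s)$, where $\tau_s$ is the smallest maximizer of $M(\tau)-s\tau$. If $|\psi_1|\leq|\psi_2|$, then $M_2-M_1$ is non-decreasing, and adding a non-decreasing function cannot move the smallest maximizer to the left.

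Now let $\psi_1,\psi_2$ be arbitrary, with $f_j=|\psi_j|$ and $\varphi_j=\psi_j^\#$. The map $\#$ is positively homogeneous, so $\min\{f_1,sf_2\}^\#\leq\min\{\varphi_1,s\varphi_2\}$ for $s>0$. As it preserves the $L^2$ norm,
\[
\int\min\{f_1^2,s^2f_2^2\}\leq\int\min\{\varphi_1^2,s^2\varphi_2^2\}\,.
\]
We integrate over $s$, using $\int_0^\infty\min\{u^2,s^2v^2\}s^{-2}ds=2uv$ for $u,v\geq0$. The result is $\int f_1f_2\leq\int\varphi_1\varphi_2$, which is equivalent to part 2.

For part 3, let $\psi\in H^1_A$ and put $G_0=e^hq$ and $G=e^h\varphi$. Then $M$ is $C^1$ on $(0,T)$, with $M'(\tau(r))=G_0(r)^2$. Let
\[
\Sigma=\{r>0:\overline M(\tau(r))=M(\tau(r))\}\,.
\]
A concave function that touches a differentiable one from above is differentiable at the point of contact, with the same derivative. Hence $\overline M$ is $C^1$ on $(0,T)$ and $G$ is continuous. Moreover, $G=G_0$ on $\Sigma$, and $G$ is constant on each component of $(0,\infty)\setminus\Sigma$.

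Let $0<r_1<r_2$. If $[r_1,r_2]$ does not meet $\Sigma$, then $G(r_1)=G(r_2)$. Otherwise let $s_1$ and $s_2$ be the first and last points of $\Sigma$ in this interval. Then $G(r_1)-G(r_2)=G_0(s_1)-G_0(s_2)$. In both cases
\[
0\leq G(r_1)-G(r_2)\leq\int_{r_1}^{r_2}[-G_0']_+\,dr\,.
\]
Thus $G$ is locally absolutely continuous and $0\leq-G'\leq[-G_0']_+$. After multiplication by $e^{-h}$ this reads
\[
0\leq|\varphi'|-\alpha\varphi\leq\big[\,|q'|-\alpha q\,\big]_+\,.
\]
Since $\int B\varphi^2\leq\int Bq^2$ by (\ref{maj2}), we conclude from (\ref{radial}) that
\begin{equation}\label{chain}
\int\big(\varphi'^2+\alpha^2\varphi^2\big)\leq\int\big[\,|q'|-\alpha q\,\big]_+^2+\int Bq^2\leq\int|\nabla_A\psi|^2\,.
\end{equation}
In particular $\varphi\in H^1_A$, the origin being a removable singularity for $H^1(\R^2)$. Theorem~\ref{thm1} is proved.
\qed

\section{Proof of Theorem~\ref{thm2}}

For $d=3$ we apply the operations $*$ and $\#$ in each plane $z={\rm const}$. By part 2 of Theorem~\ref{thm1}, the map $\#$ is continuous on $L^2(\R^2)$, so the result is measurable.

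\begin{lem}\label{lem:KI}
Let $\psi\in\h$, $q=|\psi|^*$ and $\varphi=\psi^\#$. Then $\varphi\in\h$, $\|\varphi\|_2=\|\psi\|_2$, and
\begin{equation}\label{three}
\|\nabla_A\varphi\|_2\leq\|\nabla_A\psi\|_2\,,\qquad\|\partial_z\varphi\|_2\leq\big\|\partial_z|\psi|\big\|_2\leq\|\partial_z\psi\|_2\,,\qquad\int W\varphi^2\leq\int W|\psi|^2\,.
\end{equation}
Moreover, $I(\varphi)\geq I(\psi)$, and equality implies $\varphi=q$.
\end{lem}

\noindent{\bf Proof.} The first inequality is (\ref{PS}), integrated over $z$. The second follows by applying part 2 of Theorem~\ref{thm1} to difference quotients in $z$. The third follows from $\int Wq^2\leq\int W|\psi|^2$ and (\ref{maj2}).

For the local interaction, $I(q)=I(\psi)$. By strict convexity,
\[
\varphi^p-q^p\geq\frac p2\,q^{p-2}\big(\varphi^2-q^2\big)\,,
\]
with equality only where $\varphi=q$. The right side has a non-negative integral by (\ref{maj2}), and the claim follows.

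For the Coulomb interaction, the Riesz rearrangement inequality, applied to each pair of planes, gives $I(q)\geq I(\psi)$. With $m=\varphi^2-q^2$ and $P=q^2*|X|^{-1}$,
\[
I(\varphi)-I(q)=2\int Pm+\iint\frac{m(X)m(X')}{|X-X'|}\,dX\,dX'\,.
\]
The convolution of two symmetric decreasing functions on $\R^2$ is symmetric decreasing, so $P$ is radial and non-increasing in $x$. The first term is thus non-negative by (\ref{maj2}). The second is positive unless $m=0$.
\qed
\bigskip

Lemma~\ref{lem:KI} shows that both infima in (\ref{P}) can be restricted to real functions. Now let $\psi$ be a ground state. Then $\varphi=\psi^\#$ is a ground state as well. Moreover, $\varphi=|\psi|^*$, and all inequalities in (\ref{three}) are equalities. To use the second half of Lemma~\ref{lem:E}, we need strict monotonicity.

\begin{lem}\label{lem:strict}
The function $\varphi$ is $C^1$ and strictly positive, and $-\partial_r\varphi>\alpha\varphi$ for all $r>0$ and all $z$.
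\end{lem}

\noindent{\bf Proof.} Variation in real directions gives
\[
-\Delta\varphi+(\alpha^2+W)\varphi=(\mu+N)\varphi\qquad\text{in }\R^d\,,
\]
where $\mu\in\R$, and $N$ is a positive multiple of $\varphi^{p-2}$ or of $\varphi^2*|X|^{-1}$. The nonlinearity is subcritical, so $\varphi\in W^{2,s}_{\rm loc}$ for all $s<\infty$. Thus $\varphi\in C^1$, and $\varphi>0$ by Harnack's inequality. On the connected set $\{r>0\}$ of the $(r,z)$ variables, $G=e^h\varphi$ satisfies
\begin{equation}\label{eq:G}
-G_{rr}-\Big(\frac1r-2\alpha\Big)G_r-G_{zz}=UG\,,\qquad U=\mu-B-W+N\,.
\end{equation}
Each of $-B$, $-W$ and $N$ is locally bounded and non-increasing in $r$. Hence $U_r\leq0$ in the sense of distributions.

The function $v=-G_r$ is continuous, belongs to $H^1_{\rm loc}$, and is non-negative by (\ref{def:sharp}). Differentiating (\ref{eq:G}), we obtain
\[
-v_{rr}-\Big(\frac1r-2\alpha\Big)v_r-v_{zz}+\Big(\frac1{r^2}+2\alpha'-U\Big)v=-U_rG\geq0\,.
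\]
The coefficients are locally bounded in $r>0$. By the weak Harnack inequality \cite[Thm.~8.18]{GT}, either $v>0$ everywhere or $v\equiv0$. In the latter case (\ref{eq:G}) shows that $U$ does not depend on $r$, and by monotonicity neither does $N$. This is impossible, since $N>0$ and $N\to0$ as $r\to\infty$ for a.e.\ $z$. Hence $-\partial_r\varphi-\alpha\varphi=e^{-h}v>0$.
\qed
\bigskip

We can now identify $\psi$. The first equality in (\ref{three}) means that (\ref{chain}) is an equality in almost every plane. Lemmas~\ref{lem:E} and~\ref{lem:strict} therefore give
\begin{equation}\label{slices}
\psi(x,z)=e^{i\theta(z)+iA(y(z))\cdot x}\,\varphi(x-y(z),z)\qquad\text{for a.e.\ }z\,,
\end{equation}
with $y(z)=0$ unless $B$ is constant. For $d=2$ this is (\ref{form}).

For $d=3$ it remains to show that $y$ and $e^{i\theta}$ do not depend on $z$. Both $\psi$ and $\varphi$ lie in $H^1(\R;L^2(\R^2))$, and so are continuous in $z$ with values in $L^2(\R^2)$. This implies that $y(z)$ is locally bounded. Otherwise there would be $z_n\to z$ with $|y(z_n)|\to\infty$, and $\psi(\cdot,z_n)$ would tend to zero weakly. But this sequence converges strongly, and its norm tends to $\|\varphi(\cdot,z)\|_2>0$.

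It follows that $|\psi|$ is locally bounded away from zero, so $\omega=\psi/|\psi|\in H^1_{\rm loc}(\R^3)$ and
\[
|\partial_z\psi|^2=\big|\partial_z|\psi|\big|^2+|\psi|^2|\partial_z\omega|^2\,.
\]
By equality in (\ref{three}), $\partial_z\omega=0$. In view of (\ref{slices}), both $e^{i\theta(z)}$ and $A(y(z))$ are constant. For constant $B$ the map $A$ is injective, and otherwise $y(z)=0$ already. This proves (\ref{form}).

Finally, the last equality in (\ref{three}) holds in almost every plane. Applying (\ref{shift}) with $P=W(\cdot,z)$ and $u=\varphi(\cdot,z)^2$, we see that $y=0$ unless $W$ is independent of $x$. This finishes the proof of Theorem~\ref{thm2}.
\qed
\bigskip

\noindent{\bf Proof of Corollary~\ref{cor}.} We apply Theorem~\ref{thm2} with $B=2\Omega$, $p=4$, $g=a/2$ and $W=V-\Omega^2r^2-V(0)$. On real functions (\ref{rot}) does not depend on $\Omega$, and both for the given $\Omega$ and for $\Omega=0$ the infimum can be restricted to such functions. For $\Omega=0$ it is attained by a non-negative function, because $V$ is locally bounded, $V\to\infty$ at infinity and $a<a^*$ \cite[Thm.~1]{GS}. The description of the minimizers is (\ref{form}).
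\qed

\section{Proof of Theorem~\ref{thm3}}

We abbreviate $\ell=\ell_a$, $Q_0=Q/\|Q\|_2$ and
\[
\delta=1-\frac a{a^*}\,,\qquad\alpha_0(r)=\frac{r^{\nu+1}}{\nu+2}\,,\qquad J=\int\alpha_0^2Q_0^2\,,\qquad\sigma=\frac{\ell^{\nu+2}}{\sqrt\delta}\,.
\]
By (\ref{def:l}), $\sigma$ is independent of $a$ and
\begin{equation}\label{sigma}
\sigma^2\kappa^2J=\frac1{\nu+1}\,.
\end{equation}
The letter $C$ denotes constants that do not depend on $a$.

Let $\|\psi\|_2=1$ and $f=|\psi|$. Lemma~\ref{lem:id} with the constant function $c=s\sqrt\delta$, combined with (\ref{GN}), gives
\begin{equation}\label{trade}
E_a(\psi)\geq\delta(1-s^2)\int|\nabla f|^2+s\sqrt\delta\int Bf^2\qquad\text{for all }s>0\,.
\end{equation}
Take $s=1/2$. Along a minimizing sequence, $f$ is then bounded in $H^1$ and $\int Bf^2$ is bounded. Hence $\psi$ is bounded in $L^4$, and consequently in $H^1_A$. Since $B\to\infty$, a subsequence converges strongly in $L^2$ and $L^4$. Its limit is a minimizer by weak lower semicontinuity.

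\begin{lem}\label{lem:up}
We have $\displaystyle\limsup_{a\nearrow a^*}\ \ell^2e(a)/\delta\leq(\nu+2)/(\nu+1)$.
\end{lem}

\noindent{\bf Proof.} Pick $x_0\in\mathcal Z$. After a gauge transformation we may assume that
\[
A(x_0+x)=x^\perp\int_0^1B(x_0+tx)\,t\,dt\,,
\]
so that $|A(x_0+x)|=(\kappa+o(1))\,\alpha_0(|x|)$ as $x\to0$. We use the real trial function $\ell^{-1}Q_0((x-x_0)/\ell)$, multiplied by a fixed smooth cut-off equal to one near $x_0$, and normalized. Since $Q$ and $\nabla Q$ decay exponentially, the cut-off produces errors smaller than any power of $\ell$. By dominated convergence the energy is
\[
\delta\ell^{-2}+(1+o(1))\,\kappa^2J\ell^{2\nu+2}=\delta\ell^{-2}\big(1+\sigma^2\kappa^2J+o(1)\big)\,,
\]
and the claim follows from (\ref{sigma}).
\qed
\bigskip

The next lemma fixes the length scale of a minimizer.

\begin{lem}\label{lem:scale}
Let $f_a=|\psi_a|$. For $a$ close to $a^*$,
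\begin{equation}\label{scale}
\frac1C\leq\ell^2\int|\nabla f_a|^2\leq C\,,\qquad\ell^{-\nu}\int Bf_a^2\leq C\,.
\end{equation}
\end{lem}

\noindent{\bf Proof.} Put $t=\ell^2\int|\nabla f_a|^2$ and $b=\ell^{-\nu}\int Bf_a^2$. By (\ref{trade}) and Lemma~\ref{lem:up},
\begin{equation}\label{tb}
(1-s^2)\,t+s\sigma b\leq C\qquad\text{for all }s>0\,.
\end{equation}
The choice $s=1/2$ gives both upper bounds.

We claim that $b\geq b_0$ for some $b_0>0$ independent of $a$. This is obvious in case (a). In case (b), for $0<\varepsilon\leq1$ and small $\ell$, the set $\{B<\varepsilon\ell^\nu\}$ has area at most $C\varepsilon^{2/\nu}\ell^2$. By (\ref{GN}), $\|f_a\|_4^2\leq C/\ell$. H\"older's inequality shows that $f_a^2$ has mass at most $C\varepsilon^{1/\nu}$ on this set. For a small fixed $\varepsilon$ this is less than $1/2$, and so $b\geq\varepsilon/2$.

We now fix $s$ so large that $s\sigma b_0\geq C+1$, with $C$ as in (\ref{tb}). Then (\ref{tb}) gives $t\geq s^{-2}$.
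\qed
\bigskip

Let $a_k\nearrow a^*$. We pass to subsequences without further notice, and suppress the index $k$ on $\ell$ and $\delta$. By the diamagnetic inequality and Lemma~\ref{lem:up},
\[
0\leq\ell^2\Big(\int|\nabla f_{a_k}|^2-\frac{a^*}2\int f_{a_k}^4\Big)\leq\ell^2e(a_k)\leq C\delta\to0\,.
\]
We use the compactness of optimizing sequences for (\ref{GN}) \cite{Li,W,K}: if $F_k\geq0$, $\|F_k\|_2=1$, $\|\nabla F_k\|_2\to\beta>0$ and $\frac{a^*}2\|F_k\|_4^4\to\beta^2$, then a subsequence converges in $H^1$ to $\beta Q_0(\beta\,\cdot\,)$ after translations. By Lemma~\ref{lem:scale} there are thus $\beta>0$ and $y_k\in\R^2$ such that
\begin{equation}\label{Fk}
F_k:=\ell f_{a_k}(y_k+\ell\,\cdot\,)\to R:=\beta Q_0(\beta\,\cdot\,)\qquad\text{in $H^1(\R^2)$ and a.e.}
\end{equation}

Put $B_k(x)=\ell^{-\nu}B(y_k+\ell x)$. By (\ref{scale}), $\int B_kF_k^2\leq C$. Since $R>0$ and $B\to\infty$, Fatou's lemma shows that $y_k$ is bounded, so we may assume $y_k\to x_0$.

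In case (a) we set $\kappa'=B(x_0)$ and $y=0$. In case (b), Fatou's lemma forces $x_0$ to be a zero $x_j$. Near this zero $B(x)\geq|x-x_j|^\nu/C$, so the same argument shows that $(y_k-x_j)/\ell$ is bounded. We let $y$ be its limit and set $\kappa'=\kappa_j$. In both cases
\[
B_k(x)\to\kappa'|x+y|^\nu\qquad\text{for a.e.\ }x\,.
\]
Here $\kappa'\geq\kappa$ by definition, and $\kappa'<\infty$ by Fatou's lemma.

It remains to determine $\beta$, $\kappa'$ and $y$. Let $\eta\geq0$ be continuous with compact support in $(0,R(0))$, and let $H(t)=2\int_0^t\eta(s)s\,ds$. We apply Lemma~\ref{lem:id} with $c(t)=\sqrt\delta\,\eta(\ell t)$. After dropping the last term in (\ref{id}) and the non-negative deficit in (\ref{GN}), we are left with
\[
\frac{\ell^2e(a_k)}{\delta}\geq\frac{a^*}2\int F_k^4-\int\eta(F_k)^2|\nabla F_k|^2+\sigma\int B_k\,H(F_k)\,.
\]
The first two terms converge by (\ref{Fk}), and Fatou's lemma applies to the third. Using (\ref{parts}) for the field $r^\nu$, we obtain
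\begin{equation}\label{low}
\liminf_{k\to\infty}\frac{\ell^2e(a_k)}{\delta}\geq\beta^2+\int\Big(2\sigma\kappa'\alpha_0R\,\eta(R)|R'|-\eta(R)^2R'^2\Big)+\sigma\kappa'\,Y(\eta)\,,
\end{equation}
where
\[
Y(\eta)=\int_0^\infty2s\,\eta(s)\int_{\{R>s\}}\big(|x+y|^\nu-|x|^\nu\big)\,dx\,ds\,.
\]
The sets $\{R>s\}$ are centered discs. The inner integral is therefore non-negative, and it is positive for $0<s<R(0)$ if $\nu>0$ and $y\neq0$.

Since $R'<0$ for $r>0$, the formula $\eta_*(R)=\sigma\kappa'\alpha_0R/|R'|$ defines a positive continuous function $\eta_*$ on $(0,R(0))$. The integrand in (\ref{low}) equals $(2\eta\eta_*-\eta^2)(R)\,R'^2$, which is increasing in $\eta$ for $0\leq\eta\leq\eta_*$. We let $\eta$ increase to $\eta_*$. By monotone convergence the integral tends to
\[
\sigma^2\kappa'^2\int\alpha_0^2R^2=\sigma^2\kappa'^2J\beta^{-2\nu-2}\,.
\]
With (\ref{sigma}) and Lemma~\ref{lem:up} we arrive at
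\begin{equation}\label{final}
\frac{\nu+2}{\nu+1}\geq\liminf_{k\to\infty}\frac{\ell^2e(a_k)}{\delta}\geq\beta^2+\Big(\frac{\kappa'}{\kappa}\Big)^2\frac{\beta^{-2\nu-2}}{\nu+1}+\sigma\kappa'\,Y(\eta_*)\,.
\end{equation}

The function $\beta^2+\beta^{-2\nu-2}/(\nu+1)$ has the minimum value $(\nu+2)/(\nu+1)$, attained only at $\beta=1$. Hence (\ref{final}) forces $\beta=1$, $\kappa'=\kappa$ and $Y(\eta_*)=0$. The first of these turns (\ref{Fk}) into (\ref{conv}), and the second says that $x_0\in\mathcal Z$. In case (b) the third gives $y=0$, so that $y_k$ may be replaced by $x_0$. As the sequence $a_k$ was arbitrary, (\ref{final}) and Lemma~\ref{lem:up} also yield (\ref{en}). Theorem~\ref{thm3} is proved.
\qed

\end{document}
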